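\documentclass[3p,number,sort&compress]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
\newenvironment{remark}{\par\medskip\noindent\textbf{Remark~}}{\par\medskip}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\braket}[2]{\langle#1|#2\rangle}
\newcommand{\ox}{\otimes}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dperp}{\mathrel{\perp\!\!\!\perp}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\GHZ}{\mathrm{GHZ}}

\begin{document}

\begin{frontmatter}

\title{One graph that activates the Lov\'asz number of every graph \protect\\
       and Tsirelson's bound from local orthogonality with GHZ correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
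  We exhibit a graph $H$ on $14$ vertices, with $\alpha(H)=\vartheta(H)=4$,
  such that for \emph{every} graph $G$,
  \[
    \vartheta(G) = \lim_{k\to\infty} \frac{\alpha(G\boxtimes H^{\boxtimes k})}{4^k}.
  \]
  Ac\'{\i}n, Duan, Roberson, Sainz and Winter had closed the gap between the
  independence number $\alpha$ and the Lov\'asz number $\vartheta$ with
  ancillary graphs built from $G$ and from an optimal solution of its
  semidefinite programme. Here the ancilla is fixed once and for all. Thus
  $\vartheta$ can be defined by counting independent sets, and it is the
  limiting factor by which a classical channel enlarges the zero-error codes
  of one particular other classical channel.

  As consequences, $\vartheta$ is the only graph parameter that has three
  elementary formal properties and is tight on $H$, and it is the amount that
  $G$ adds, in the limit, to the Shannon capacity of many disjoint copies of $H$.
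  The graph $H$ occurs among the events of the Greenberger--Horne--Zeilinger
  (GHZ) experiment. It follows that a no-signalling box, in any Bell scenario,
  satisfies local orthogonality jointly with arbitrarily many GHZ boxes if and
  only if it is almost quantum.
\end{abstract}

\end{frontmatter}


\section{Independence number, Lov\'asz number and activation}
\label{sec:intro}
Graphs are finite, simple and non-empty. We call two vertices
\emph{orthogonal}, $u\perp v$, if they are distinct and not adjacent. The
\emph{independence number} $\alpha(G)$ is the largest size of a set of pairwise
orthogonal vertices. The \emph{strong product} $G\boxtimes G'$ has the words
$vv'$, with $v\in V(G)$ and $v'\in V(G')$, as its vertices, and
\[
  uu' \perp vv' \quad\text{iff}\quad u\perp v \ \text{ or }\ u'\perp v'.
\]
If the edges of $G$ join the inputs that a noisy channel may confuse, then the
independent sets of the power $G^{\boxtimes k}$ are its zero-error codes of
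length $k$. Their growth rate $\Theta(G)=\sup_k \alpha(G^{\boxtimes k})^{1/k}$
is the \emph{Shannon capacity} \cite{Shannon1956}.

An \emph{orthonormal representation (OR)} of $G$ is a family of real unit
vectors $\ket{\phi_v}$ with $\braket{\phi_u}{\phi_v}=0$ whenever $u\perp v$.
Lov\'asz \cite{Lovasz1979} introduced the number
\begin{equation}
  \label{eq:theta}
  \vartheta(G) = \max \sum_v \braket{\psi}{\phi_v}^2 \ \text{ s.t. }\
   \{\ket{\phi_v}\} \text{ is an OR of } \overline{G},\ \ket{\psi} \text{ a unit vector}.
\end{equation}
It is the value of a semidefinite programme, it bounds $\alpha$ from above, and
it is multiplicative under $\boxtimes$. Hence $\alpha\leq\Theta\leq\vartheta$.
Haemers \cite{Haemers1979} showed that the second inequality can be strict, so
the independent sets in the powers of $G$ do not in general account for
$\vartheta(G)$. Duan and Winter \cite{DuanWinter2016} did obtain $\vartheta$
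as a zero-error capacity, by passing to quantum channels assisted by
no-signalling correlations.

A different approach is to multiply $G$ with other graphs. In this way Rosenfeld
\cite{Rosenfeld1967} and Hales \cite{Hales1973} identified the fractional
packing number of $G$ as the maximum of $\alpha(G\boxtimes G')/\alpha(G')$.
Ac\'{\i}n, Duan, Roberson, Sainz and Winter \cite{ADRSW} proved the counterpart
for the Lov\'asz number,
\begin{equation}
  \label{eq:adrsw}
  \sup_{G'} \frac{\alpha(G\boxtimes G')}{\vartheta(G')} = \vartheta(G),
\end{equation}
and speak of \emph{activation} by the ancilla $G'$. Their ancillas are blow-ups
of $\overline{G}$, in which the multiplicity of $v$ is approximately
proportional to the term $\braket{\psi}{\phi_v}^2$ of an optimal solution of
(\ref{eq:theta}). The geometry behind $\vartheta(G)$ is therefore put into the
ancilla by hand, separately for each $G$.

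The same feature appears in the foundations of quantum theory. The
\emph{exclusivity principle} \cite{Cabello2013}, known as \emph{local
orthogonality} in Bell scenarios \cite{LO}, says that the probabilities of
pairwise exclusive events add up to at most $1$. Yan \cite{Yan2013} and Amaral,
Terra Cunha and Cabello \cite{ATC2014} derived from it the Lov\'asz bound for any
given graph, assuming that all quantum correlations of the complementary graph
can be produced; see also \cite{AFLS,NVT2024}. Other derivations add a
postulate of maximality \cite{Cabello2019,Cabello2026}. It is natural to ask
whether finitely many ancillary experiments, or graphs, could suffice for all
$G$. We show that a single small one does.

\medskip
In Section~\ref{sec:main} we define the graph $H$, state the limit formula, and
reduce it to a stronger theorem: every weighted graph with Lov\'asz number at
most $1$ can be realized by independent sets in the powers of $H$.
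Sections~\ref{sec:hardy}, \ref{sec:vectors} and \ref{sec:approx} contain the
three steps of its proof. Section~\ref{sec:parameters} gives an axiomatic
characterization of $\vartheta$ and an application to the Shannon capacity, and
Section~\ref{sec:bell} treats Bell correlations. Open problems are collected in
Section~\ref{sec:discussion}, and the known results on which we rely are stated
in \ref{app:facts}.


\section{A fixed ancilla attaining the Lov\'asz number}
\label{sec:main}
A \emph{weighted graph} $(G,p)$ is a graph with a function
$p:V(G)\to\RR_{\geq0}$. Weights add over sets of vertices and multiply in
strong products; for $\alpha(G,p)$ and $\vartheta(G,p)$ see \ref{app:facts}.

Let $\Pi$ be the weighted graph with the eleven vertices
\[
  a_0,a_1,a_2,a_3,\ \ b_0,b_1,b_2,b_3 \ \text{ of weight } \tfrac14,
  \qquad
  c_1,c_2,c_3 \ \text{ of weight } \tfrac12,
\]
in which two distinct vertices are orthogonal if and only if they lie together
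in one of the eight sets
\begin{equation}
  \label{eq:contexts}
  A=\{a_0,a_1,a_2,a_3\},\quad B=\{b_0,b_1,b_2,b_3\},\quad
  \{c_i,a_j,a_l\},\quad \{c_i,b_0,b_i\}
  \qquad \bigl(\{i,j,l\}=\{1,2,3\}\bigr).
\end{equation}
Let $H$ be the unweighted graph obtained from $\Pi$ by replacing each $c_i$ with
two non-adjacent copies. It has $14$ vertices. We abbreviate
$\Pi^{\boxtimes k}$ to $\Pi^k$, and denote its weight function by $w$.

\begin{theo}
  \label{thm:main}
  We have $\alpha(H)=\vartheta(H)=4$. For every graph $G$, the sequence
  $\alpha(G\boxtimes H^{\boxtimes k})/4^k$ is non-decreasing, and
  \[
    \lim_{k\to\infty}\frac{\alpha(G\boxtimes H^{\boxtimes k})}{4^k}=\vartheta(G),
    \quad\text{that is,}\quad
    \lim_{k\to\infty}\frac{\alpha(G\boxtimes H^{\boxtimes k})}
                          {\vartheta(G\boxtimes H^{\boxtimes k})}=1 .
  \]
  More generally, $\alpha\bigl((G,p)\boxtimes\Pi^k\bigr)\to\vartheta(G,p)$ for
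  every weighted graph $(G,p)$.
\end{theo}

\medskip\noindent
{\bf Events and their vectors.}
An independent set of a weighted graph, possibly empty, will be called an
\emph{event}, and an event of weight $1$ a \emph{context}. The sets
(\ref{eq:contexts}) are contexts. For events we write $X\perp Y$ if $x\perp y$
for all $x\in X$ and $y\in Y$, and in that case $X+Y$ denotes their union, which
is again an event. Juxtaposition $XY$ and powers $X^j$ denote Cartesian
products, which are events of the strong product. We omit the braces around
singletons.

In Dirac notation, let $\ket0,\ldots,\ket3$ be an orthonormal basis of $\RR^4$,
and put
\[
  \ket{a_i}=\tfrac12\ket{i},\qquad \ket{h}=\sum_{i=0}^3\ket{a_i},\qquad
  \ket{b_i}=\tfrac12\ket{h}-\ket{a_i},\qquad \ket{c_i}=\ket{a_0}+\ket{a_i}.
\]
Then $\ket{h}$ is a unit vector, and
\begin{equation}
  \label{eq:gram}
  \braket{a_i}{a_j}=\braket{b_i}{b_j}=\tfrac14\delta_{ij},\qquad
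  \braket{a_i}{b_j}=\tfrac18-\tfrac14\delta_{ij}.
\end{equation}
To a word of $\Pi^k$ we assign the tensor product of the vectors of its letters,
and to an event $X$ the sum $\ket{X}$ of the vectors of its words. We write
$\ket{h}$ also for $\ket{h}^{\ox k}$. From (\ref{eq:gram}),
\begin{equation}
  \label{eq:vectors}
  \braket{X}{X}=\braket{h}{X}=w(X),\qquad
  X\perp Y\ \Longrightarrow\ \braket{X}{Y}=0 .
\end{equation}
In particular $\|\ket{h}-\ket{X}\|^2=1-w(X)$, so every context has the vector
$\ket{h}$.

\begin{defn}
  A weighted graph $(G,p)$ is \emph{realizable} if for every $\eps>0$ there are
  $k\geq 1$ and events $F_v$ of $\Pi^k$, $v\in V(G)$, such that
  $w(F_v)\geq p(v)-\eps$ for all $v$, and $F_u\perp F_v$ whenever $u\perp v$.
\end{defn}

The weights may be approximate, but the orthogonality has to be exact.
Theorem~\ref{thm:main} rests on the following result, whose proof is completed
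in Section~\ref{sec:approx}.

\begin{theo}
  \label{thm:realizable}
  A weighted graph $(G,p)$ is realizable if and only if $\vartheta(G,p)\leq1$.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After normalization, the vectors above form an OR of $\Pi$. By
(\ref{eq:vectors}) and (\ref{eq:min}) we get $\vartheta(\Pi)\leq1$, and hence
$\alpha(\Pi)=\vartheta(\Pi)=1$. Since $H$ is the blow-up of $\Pi$ with
multiplicities $4w$, it follows that $\alpha(H)=\vartheta(H)=4$. Monotonicity
in $k$, for both $H$ and $\Pi$, comes from multiplying an independent set by
$A$. The upper bounds by $\vartheta(G)$ and $\vartheta(G,p)$ come from
(\ref{eq:mult}).

For the lower bound, take an optimal OR of $\overline{G}$ and unit vector in
(\ref{eq:max}), and let $q(v)=\braket{\psi}{\phi_v}^2$. Then
$\sum_v p(v)q(v)=\vartheta(G,p)$, and $\vartheta(\overline{G},q)\leq1$ by
(\ref{eq:min}). This is the weighted ancilla of \cite{Yan2013,ADRSW}.
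Theorem~\ref{thm:realizable} gives events $F_v$ of some $\Pi^k$, with
$w(F_v)\geq q(v)-\eps$ and $F_u\perp F_v$ for all edges $uv$ of $G$. The set
$\bigcup_v vF_v$ is independent in $(G,p)\boxtimes\Pi^k$, and its weight is at
least $\vartheta(G,p)-\eps\sum_vp(v)$.

Finally, consider the letterwise map $H^{\boxtimes k}\to\Pi^k$ that identifies
the two copies of each $c_i$. The preimage of an event $X$ is an independent set
of size $4^kw(X)$, and orthogonal events have orthogonal preimages. For $p=1$ we
thus obtain $\alpha(G\boxtimes H^{\boxtimes k})\geq4^k(\vartheta(G)-\eps|V(G)|)$.
\end{proof}

\begin{remark}
The pentagon, although $\Theta(C_5)=\vartheta(C_5)$, cannot take the place of
$H$. For the variants $\vartheta^-$ and $\vartheta^+$ of Schrijver and Szegedy
one has
$\alpha(G\boxtimes G')\leq\vartheta^-(G\boxtimes G')\leq\vartheta^-(G)\,\vartheta^+(G')$
\cite{ADRSW}. As $\vartheta^+(C_5)=\sqrt5$, this gives
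$\alpha(G\boxtimes C_5^{\boxtimes k})/5^{k/2}\leq\vartheta^-(G)$, which can be
smaller than $\vartheta(G)$ \cite{Schrijver1979}. The same argument excludes
every graph with $\vartheta^+=\vartheta$. In this sense the negative entries in
(\ref{eq:gram}) are necessary.
\end{remark}

Before turning to Theorem~\ref{thm:realizable}, we record the elementary
closure properties. The last one is the familiar device of repeating an
experiment until it succeeds.

\begin{lem}
  \label{lem:closure}
  \begin{enumerate}
  \item[(a)] $\Pi$ is realizable. Strong products of realizable weighted graphs
     are realizable, and so are limits of realizable weights on a fixed graph.
  \item[(b)] Let $(G',p')$ be realizable, and let $F_v$, $v\in V(G)$, be events
     of $G'$ with $F_u\perp F_v$ whenever $u\perp v$. If $p'(F_v)\geq p(v)$ for
     all $v$, then $(G,p)$ is realizable.
  \item[(c)] Suppose that in (b) there is also an event $R$, orthogonal to all
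     $F_v$, with $p'(R)\geq1-\delta$, where $0<\delta<1$. Then it is enough to
     have $p'(F_v)\geq\delta\,p(v)$ for all $v$.
  \end{enumerate}
\end{lem}
\begin{proof}
For (a), use singletons and products of events; the claim on limits is
immediate. For (b), replace every vertex of $G'$ by the event realizing it, and
take unions. For (c), the same replacement lets us assume that $R$ and the $F_v$
are events of $\Pi^k$, at the price of lowering each weight by at most $\eps$.
The events $\sum_{j=0}^{m-1}R^jF_vA^{k(m-1-j)}$ then have the required
orthogonalities, and their weights are $w(F_v)\sum_{j<m}w(R)^j$. Let
$m\to\infty$ and then $\eps\to0$.
\end{proof}


\section{Hardy's paradox and the removal of edges}
\label{sec:hardy}
Suppose that two contexts have the same vector, and that $u$ is orthogonal to
all but one of the vertices in which they differ. Then the vector of $u$ is
orthogonal to the vector of the remaining one as well. In this section we show
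that realizability respects this deduction.

The tool is the pentagonal form of Hardy's paradox \cite{Hardy1993,CBTB2013},
equivalently the three-box paradox \cite{AV1991}. We strengthen it by taking
conjunctions and disjunctions over many copies, similarly to the distillation
protocol of \cite{Naik2023}.

\begin{lem}
  \label{lem:hardy}
  For every $0<\kappa<1$, some power $\Pi^k$ has events $L,L',M,M',N,Z$ such that
  \[
    L+M+N,\quad L+L',\quad M+M' \ \text{ are contexts},\qquad
    Z\perp L',\quad Z\perp M',\qquad w(Z)\geq\kappa\,w(L)>0 .
  \]
\end{lem}
\begin{proof}
Let $P=a_1+a_2$, and define in $\Pi^2$
\begin{align*}
  L_1&=PP, & L_1'&=c_3A+Pc_3, & N_1&=AA\setminus(L_1+M_1),\\
  M_1&=a_3P+Pa_3, & M_1'&=c_3c_3+c_1a_1+c_2a_2+a_1c_2+a_2c_1, & T&=(b_0+b_3)^2 .
\end{align*}
Identify $a_i$ with the set $\{i\}$ and $c_i$ with $\{0,i\}$. Two of these
letters are orthogonal exactly when the sets are disjoint, and words become
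rectangles in $\{0,1,2,3\}^2$. The rectangles of $L_1+L_1'$ partition this
square, and so do those of $M_1+M_1'$. Hence both are contexts, as is
$L_1+M_1+N_1=AA$. Moreover $T\perp L_1'$, because $c_3\perp b_0,b_3$, and
$b_0b_0\perp M_1'$, because every word of $M_1'$ contains some $c_i$.

In $\Pi^{2m}$, put
\begin{align*}
  L&=L_1^m, & L'&=\sum_{j<m}L_1^j\,L_1'\,A^{2(m-1-j)}, & N&=(L_1+N_1)^m\setminus L,\\
  M'&=(M_1')^m, & M&=\sum_{j<m}(M_1')^j\,M_1\,A^{2(m-1-j)}, & Z&=T^m\setminus(T\setminus b_0b_0)^m .
\end{align*}
Then $L+L'$ and $M+M'$ are contexts. The event $L+N=(L_1+N_1)^m$ is orthogonal
to $M$, and has the same weight $(3/4)^m$ as $M'$, so $L+M+N$ is a context too.
Every word of $Z$ has all its blocks in $T$ and at least one block equal to
$b_0b_0$. This gives $Z\perp L'$ and $Z\perp M'$. Finally, $w(L)=4^{-m}$ and
$w(Z)=4^{-m}\bigl(1-(3/4)^m\bigr)$, so it suffices to take $m$ large.
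\end{proof}

\begin{lem}[Edge removal]
  \label{lem:exchange}
  Let $(G,p)$ be realizable, let $C$ and $C'$ be contexts of $(G,p)$, and let
  $v\in C\setminus C'$. Let $uv$ be an edge of $G$ such that $u$ is orthogonal to
  every vertex of the symmetric difference $C\triangle C'$ other than $v$. Then
  $(G-uv,p)$ is realizable.
\end{lem}
\begin{proof}
If $p(v)=0$, represent $v$ by the empty event. So let $p(v)>0$. Fix
$\kappa$, take the events of Lemma~\ref{lem:hardy}, and write $\lambda=w(L)$.
In $(G,p)\boxtimes\Pi^k$ consider
\[
  v^+ = vM' + (C\cap C')\,L' + \bigl(C\setminus(C'\cup v)\bigr)N + (C'\setminus C)\,M .
\]
This is an event. Indeed, words from different summands are orthogonal in the
first position, unless one has its first letter in $C\setminus C'$ and the other
in $C'\setminus C$. In that case we use $M'\perp M$ or $N\perp M$. Since
$w(M')=w(L)+w(N)$ and $w(L')=w(M)+w(N)$, the weight of $v^+$ is
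\[
  p(v)\,w(L)+p(C)\,w(N)+p(C')\,w(M)=\lambda\,p(v)+1-\lambda .
\]
The hypothesis on $u$ together with $Z\perp M',L'$, and the relations
$L\perp L',N,M$, give respectively
\begin{equation}
  \label{eq:vplus}
  v^+\perp uZ,\qquad v^+\perp xL\quad\text{for all } x\perp v \text{ in } G .
\end{equation}
So $v^+$ has the orthogonalities that we want, but it also carries the unwanted
weight $1-\lambda$. We deal with this by an iteration.

Write $G^-=G-uv$ and $D=C\setminus v$, and note that $u\notin C$. Suppose that
$(G^-,q)$ is realizable and that $q=p$ on $C$. By Lemma~\ref{lem:closure}(b)
this is the case if $q$ equals $p$ on $C$ and vanishes elsewhere. In the
realizable product $(G^-,q)\boxtimes(G^-,q)\boxtimes(G,p)\boxtimes\Pi^k$ define
\[
  \begin{array}{rclclcll}
    F_x &=& x\,C\,C\,L' &+& v\,C\,x\,L &+& D\,x\,C\,L & \quad (x\neq u,v),\\
    F_u &=& u\,C\,C\,L' &+& v\,C\,u\,Z &+& D\,u\,C\,L, &\\
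    F_v &=&             & & v\,C\,v^+  &+& D\,v\,C\,L. &
  \end{array}
\]
We check that these are events, and that $F_x\perp F_y$ whenever $x\perp y$ in
$G^-$. The third column is orthogonal to the first because $L\perp L'$, and to
the second because $D\perp v$. The first column is orthogonal to all entries of
the second other than $vCv^+$, because $L'\perp L,Z$. That remaining entry has
to be compared only with the $xCCL'$ for which $x\perp v$ in $G^-$, and here the
first position suffices. Within the first and third columns we use $x\perp y$ in
$G^-$. Within the second we use $x\perp y$ in $G$ if $x,y\neq v$, and
(\ref{eq:vplus}) otherwise.

Put $t=\lambda\,p(v)>0$. The weight of $F_v$ is
\[
  p(v)\bigl(\lambda\,p(v)+1-\lambda\bigr)+\bigl(1-p(v)\bigr)\,p(v)\,\lambda=p(v).
\]
For $x\neq u,v$, the weight of $F_x$ is
\[
  (1-\lambda)\,q(x)+t\,p(x)+(\lambda-t)\,q(x)=(1-t)\,q(x)+t\,p(x),
\]
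and similarly that of $F_u$ is at least $(1-t)q(u)+t\kappa\,p(u)$. Let
$p_\kappa$ be $p$ with the value at $u$ multiplied by $\kappa$. We have shown
that the weight $(1-t)q+t\,p_\kappa$ is realizable on $G^-$, and it again agrees
with $p$ on $C$. The iterates of this step converge to $p_\kappa$, and
$p_\kappa\to p$ as $\kappa\to1$. Lemma~\ref{lem:closure}(a) concludes the proof.
\end{proof}


\section{From orthogonal vectors to orthogonal events}
\label{sec:vectors}
The implication in (\ref{eq:vectors}) cannot be reversed, since $\braket{X}{Y}$
can vanish by cancellation of positive and negative terms. We now show that, for
the purpose of realizability, such a cancellation is as good as $X\perp Y$.

Call an event of $\Pi^k$ \emph{testable} if it is contained in a context. Single
words are testable, and so are subsets and products of testable events. If
$C_e$ is a context for each $e\in A^r$, then $\sum_e C_e\,e$ is a context. Hence
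$\sum_e X_e\,e$ is testable whenever all $X_e$ are. Following the theory of test
spaces \cite{Wilce2009}, call two events \emph{perspective}, $X\equiv X'$, if they
have a common complement, i.e.~an event $K$ such that $X+K$ and $X'+K$ are both
contexts. Perspective events have the same vector. From (\ref{eq:contexts}) we
read off
\begin{equation}
  \label{eq:persp}
  A\equiv B,\qquad a_0+a_i\equiv c_i\equiv b_j+b_l,\qquad a_j+a_l\equiv b_0+b_i
  \qquad\bigl(\{i,j,l\}=\{1,2,3\}\bigr).
\end{equation}

\begin{theo}
  \label{thm:numeric}
  Let $G$ be a graph, and let $X_v$, $v\in V(G)$, be testable events of $\Pi^k$
  with $\braket{X_u}{X_v}=0$ whenever $u\perp v$. Then $G$ with the weights
  $w(X_v)$ is realizable.
\end{theo}

The proof uses two auxiliary objects. The first is the smallest symmetric
relation $\dperp$ on the testable events of $\Pi^k$ that contains $\perp$ and
obeys the following rules.
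\begin{enumerate}
  \item[(R1)] If $Y_1+Y_2$ is testable, and $X$ is related to two of the events
    $Y_1$, $Y_2$, $Y_1+Y_2$, then it is related to the third.
  \item[(R2)] If $X\dperp Y$ and $Y\equiv Y'$, then $X\dperp Y'$.
\end{enumerate}
The second is the commutative monoid $\cM_k$ generated by the symbols $[X,Y]$,
for testable events $X,Y$ of $\Pi^k$, subject to the relations
\begin{enumerate}
  \item[(M1)] $[X,Y]=0$ if $X\perp Y$,
  \item[(M2)] $[X,Y]=[X,Y']$ if $Y\equiv Y'$,
  \item[(M3)] $[X,Y+Y']=[X,Y]+[X,Y']$ if $Y+Y'$ is testable,
\end{enumerate}
and to the analogues of (M2) and (M3) in the first argument. One may think of
$[X,Y]$ as a formal inner product. The map $[X,Y]\mapsto\braket{X}{Y}$ extends
to a homomorphism $\cM_k\to\RR$.

\begin{lem}
  \label{lem:rigid}
  If $X,Y$ are testable events of $\Pi^k$ with $\braket{X}{Y}=0$, then
  $[XA,YA]=0$ in $\cM_{k+1}$.
\end{lem}
\begin{proof}
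We begin with $\cM_1$. Let $\{i,j,i',j'\}=\{0,1,2,3\}$. By (\ref{eq:persp}), the
events $a_i+a_j$ and $b_{i'}+b_{j'}$ are linked by one or two perspectivities,
and so are $b_i+b_j$ and $a_{i'}+a_{j'}$. Therefore
\[
  [a_i,b_i]+[a_i,b_j]=[a_i,a_{i'}+a_{j'}]=0,\qquad
  [a_i,b_j]+[a_j,b_j]=[b_{i'}+b_{j'},b_j]=0 .
\]
So there is an invertible element $g$ such that $[a_i,b_j]=g$ for all $i\neq j$,
and $[a_i,b_i]=-g$ for all $i$. In the same way $[b_j,a_i]=g'$ and
$[b_i,a_i]=-g'$, for an invertible $g'$. Using $A\equiv B$,
\[
  [a_i,a_i]=[a_i,A]=[a_i,B]=2g,\qquad
  [a_i,a_i]=[B,a_i]=2g',\qquad
  [b_i,b_i]=[A,b_i]=2g .
\]
Also $c_i$ can be replaced by $a_0+a_i$ in either argument. Hence $\cM_1$ is a
group, generated by $g$ and $g'$, in which $2g=2g'$ and $[A,A]=8g$.

The defining relations remain valid when the arguments are multiplied by fixed
testable events. This is clear for (M1) and (M3). For (M2), let $K$ be a common
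complement of the events $Y,Y'$ of $\Pi$, and let $W+W'$ be a context. Then
$KW+AW'$ is a common complement of $YW$ and $Y'W$. Consequently there is a
homomorphism
\[
  \cM_1^{\ox(k+1)}\to\cM_{k+1},\qquad
  [X_1,Y_1]\ox\cdots\ox[X_{k+1},Y_{k+1}]\mapsto[X_1\cdots X_{k+1},\,Y_1\cdots Y_{k+1}].
\]
Splitting $X$ and $Y$ into words, we see that $[XA,YA]$ is the image of
$\theta\ox8g=8\theta\ox g$ for some $\theta\in\cM_1^{\ox k}$. Because $2g=2g'$,
this element equals $n\,g^{\ox(k+1)}$ for an integer $n$. Mapping on to $\RR$,
and using (\ref{eq:gram}), we find $n\,8^{-(k+1)}=\braket{X}{Y}=0$. Thus $n=0$.
\end{proof}

For $r\geq1$, let $e_0=a_0^r$, and for $1\leq i\leq r$ let $e_i$ be the word
$e_0$ with its $i$-th letter changed to $a_1$.

\begin{lem}
  \label{lem:tables}
  If $[X,Y]=0$ in $\cM_k$, then $Xe_1\dperp Ye_1$ in $\Pi^{k+r}$ for all
  sufficiently large $r$.
\end{lem}
\begin{proof}
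A \emph{table} has cells $0,1,\ldots,r$, and cell $i$ holds a pair $(X_i,Y_i)$
of testable events of $\Pi^k$. The cell is \emph{empty} if both events are. The
table is \emph{good} if the testable events $\bX=\sum_iX_ie_i$ and
$\bY=\sum_iY_ie_i$ satisfy $\bX\dperp\bY$. We claim that each of the following
moves, and its inverse, preserves goodness. By symmetry, the same then holds
with the roles of the two events in each pair interchanged.

\medskip
\underline{Move 1}: \emph{put a pair $(U,W)$ with $U\perp W$ into an empty cell $i$.}
We have $\bX\perp We_i$ and $Ue_i\perp\bY+We_i$, so (R1) can be applied twice.

\medskip
\underline{Move 2}: \emph{replace $Y_i$ by a perspective event.}
This replaces $\bY$ by a perspective event, so (R2) applies.

\medskip
\underline{Move 3}: \emph{if cells $0$ and $i\geq1$ hold $(U,\emptyset)$ and
$(U,W+W')$, change them to $(U,W)$ and $(U,W')$.}
For an event $E$ of $\Pi$, write $E^*=a_0^{i-1}E\,a_0^{r-i}$. Thus $a_0^*=e_0$
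and $a_1^*=e_i$, and every word of $A^r\setminus A^*$ is orthogonal to every
$E^*$. For testable $E$ let
\[
  \bY(E)=WE^*+W'e_i+\sum_{j\neq0,i}Y_je_j .
\]
The move changes $\bY(a_1)$ to $\bY(a_0)$. If $E+K$ and $W+W'+W''$ are contexts,
then $\bY(E)$ is contained in a context of the form
\[
  W(E+K)^*+(W'+W'')A^*+\sum_{e\in A^r\setminus A^*}C_e\,e .
\]
This shows that $\bY(E)$ is testable, and that $E\equiv E'$ implies
$\bY(E)\equiv\bY(E')$. For the same reason, $\bX$ is perspective to the event
$\bX'$ in which the part $U(a_0+a_1)^*$ is replaced by $Uc_1^*$. Now $\bX'$ is
orthogonal to $Wb_0^*$ and $Wb_1^*$, while $\bX$ is orthogonal to $Wa_2^*$. With
(R2) we get
\[
  \bX\dperp Wy^*\qquad\text{for } y\in\{a_2,b_0,b_1\}.
\]
In the sequence
\[
  a_1,\quad a_1+a_2,\quad b_0+b_3,\quad b_3,\quad b_1+b_3,\quad c_2,\quad a_0+a_2,\quad a_0,
\]
each step either adds or removes one of $a_2,b_0,b_1$, or is a perspectivity
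from (\ref{eq:persp}). By (R1) and (R2), the relation $\bX\dperp\bY(E)$
therefore holds for all members $E$ of the sequence or for none. This proves the
claim.

\medskip
Suppose that cell $0$ is empty. Moves 1 and 3 split the pair $(U,W+W')$ in
cell $i$ into $(U,W)$ in cell $0$ and $(U,W')$ in cell $i$. For $W'=\emptyset$,
followed by the inverse of Move 1, this transports the content of cell $i$ to
cell $0$. Run backwards, it transports the content of cell $0$ to any empty
cell. So we can use cell $0$ as a workspace, and apply any of the defining
relations of $\cM_k$, in either direction, to the formal sum stored in the cells
$1,\ldots,r$, as long as there is room for its terms.

The equation $[X,Y]=0$ means that a finite sequence of such steps leads from the
formal sum $[X,Y]$ to the empty sum. If $r$ exceeds the number of terms of every
sum in this sequence, then our moves lead from the table whose only entry is
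$(X,Y)$, in cell $1$, to the empty table. The latter is good, and hence so is
the former.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:numeric}]
By Lemmas~\ref{lem:rigid} and \ref{lem:tables}, there is an $r$ such that
$X_uAe_1\dperp X_vAe_1$ for all pairs $u\perp v$. Let $\Gamma$ be the weighted
graph whose vertices are the non-empty testable events of $\Pi^{k+1+r}$, with
weights $w$ and with $\dperp$ as its orthogonality relation. This relation is
irreflexive on non-empty events, because the rules preserve orthogonality of the
vectors.

We claim that $\Gamma$ is realizable. With $\perp$ in place of $\dperp$ this is
trivial. The relation $\dperp$ is reached from $\perp$ by finitely many
applications of the rules, and each application that produces a new pair is an
instance of Lemma~\ref{lem:exchange}. For (R1) the two contexts are
$\{Y_1,Y_2,K\}$ and $\{Y_1+Y_2,K\}$, where $K$ is a complement of $Y_1+Y_2$. For
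(R2) they are $\{Y,K\}$ and $\{Y',K\}$, where $K$ is a common complement. Here
$K$ is omitted if it is empty; if any of the other events is empty, the rule
produces nothing new.

Represent $v$ by the vertex $X_vAe_1$ of $\Gamma$, or by the empty set if
$X_v=\emptyset$. Its weight is $4^{-r}w(X_v)$. The vertex
$R=A^{k+1}(A^r\setminus e_1)$ is orthogonal to all of these, and has weight
$1-4^{-r}$. Lemma~\ref{lem:closure}(c) gives the theorem.
\end{proof}


\section{Approximating an orthonormal representation}
\label{sec:approx}
It remains to find testable events whose vectors imitate a given OR. The main
step is the one-dimensional case.

\begin{lem}
  \label{lem:fan}
  For every finite set $T\subset\RR$ and every $\eps>0$, there are $k$, a vector
  $\ket{\mu}\in(\RR^4)^{\ox k}$ with $0<\|\mu\|\leq1$, and testable events
  $E_t$ of $\Pi^k$, such that
  \[
    \bigl\|\ket{E_t}-t\ket{\mu}\bigr\|\leq\eps\,\|\mu\|\qquad\text{for all } t\in T .
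  \]
\end{lem}
\begin{proof}
Fix $m\geq1$ and let $Q=A^m\setminus a_0^m$. We have the two expansions
\[
  \ket{a_0}=\tfrac12\bigl(-\ket{b_0}+\ket{b_1}+\ket{b_2}+\ket{b_3}\bigr),\qquad
  \ket{Q}=\ket{h}-\ket{a_0}^{\ox m}=\sum_{y\in B^m}(1\pm2^{-m})\ket{y},
\]
where both signs occur in the last sum. Each has the form
$\ket{X}=\sum_y\ell_y\ket{y}$, with $y$ running over a context. By
(\ref{eq:vectors}), $\Pr(y)=\ell_y^2\,w(y)/w(X)$ is a probability distribution,
and we regard the coefficient $\ell$ as a random variable. For $X=a_0$ it takes
both values $\pm\frac12$. For $X=Q$ it is positive and non-constant, and
\[
  \EE\,\frac1\ell=\frac{\sum_y\ell_y\,w(y)}{w(Q)}=\frac{\braket{h}{Q}}{w(Q)}=1,
\]
so that $\EE\log\ell>0$ by Jensen's inequality.

Let $\ket{\mu}=\ket{a_0}^{\ox n}\ox\ket{Q}^{\ox n}$ and $E_0=\emptyset$. For
$t\neq0$ we expand some of the tensor factors, from left to right, deciding
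separately in each term whether to go on. Let $\Lambda$ be the product of the
coefficients picked up so far, initially $1$. In a first phase we expand factors
$\ket{a_0}$ until $0<t\Lambda\leq1$. In a second phase we expand factors
$\ket{Q}$ until $t\Lambda\geq1$. If the factors run out before a phase is
complete, we stop and call the term a failure. All other factors are left as
they are. The result is
\[
  \ket{\mu}=\sum_\pi\Lambda_\pi\ket{X_\pi},
\]
where $\pi$ runs over the possible histories. The event $X_\pi$ is the product
of the chosen words at the expanded factors, and of $a_0$ or $Q$ at the others.

The $X_\pi$ are disjoint subsets of one context, namely the one obtained by
using $A$ and $A^m$ in place of $a_0$ and $Q$ at the unexpanded factors.
Moreover $\Lambda_\pi^2\,w(X_\pi)=\Pr(\pi)\,\|\mu\|^2$, where $\Pr(\pi)$ is the
probability of the history $\pi$ when the steps are drawn independently from the
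distributions above. With an unlimited supply of factors, both phases end almost
surely: the first because each step halves $|\Lambda|$ and changes its sign with
probability $\frac14$, the second by the law of large numbers. So the
probability of failure tends to $0$ as $n\to\infty$. In a successful history,
$1\leq t\Lambda_\pi\leq1+2^{-m}$.

Let $E_t$ be the union of the $X_\pi$ over the successful histories. It is
testable, and
\[
  \frac{\|\ket{E_t}-t\ket{\mu}\|^2}{\|\mu\|^2}
  =\sum_{\pi\text{ successful}}\Pr(\pi)\Bigl(\frac{1}{\Lambda_\pi}-t\Bigr)^2
    +t^2\Pr(\text{failure})
  \leq t^2\bigl(4^{-m}+\Pr(\text{failure})\bigr).
\]
Choosing first $m$ and then $n$ large makes this at most $\eps^2$ for all
$t\in T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realizable}]
If $(G,p)$ is realizable, normalize the vectors $\ket{F_v}$, giving each empty
$F_v$ a new orthogonal direction. By (\ref{eq:vectors}) this is an OR of $G$
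whose squared overlaps with $\ket{h}$ are at least $p(v)-\eps$. Hence
$\vartheta(G,p)\leq1$, by (\ref{eq:min}) and continuity in the weights.

Conversely, let $\vartheta(G,p)\leq1$. By (\ref{eq:min}) there are an OR
$\{\ket{\phi_v}\}$ of $G$ and a unit vector $\ket{\tau_0}$ in $\RR^d$, with
$q(v):=\braket{\tau_0}{\phi_v}^2\geq p(v)$; here $0$ is a label outside $V(G)$.
We may assume that $d=4^j$ with $j\geq1$, and label the coordinates by the words
$e\in A^j$. The vectors $\ket{\tau_v}=\braket{\tau_0}{\phi_v}\ket{\phi_v}$ satisfy
\[
  \braket{\tau_v}{\tau_v}=\braket{\tau_0}{\tau_v}=q(v),\qquad
  \braket{\tau_u}{\tau_v}=0\quad\text{for } u\perp v .
\]
Let $\eps>0$ be small. The constants in the $O(\cdot)$ terms below depend only
on $d$ and $|V(G)|$.

\medskip
\underline{Approximate orthogonality}:
Apply Lemma~\ref{lem:fan} to the set of all coordinates $\tau_v(e)$, for
$v\in V(G)\cup\{0\}$. Define $\delta=\|\mu\|^2/d\leq\frac14$ and the testable
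events
\[
  F_v=\sum_{e\in A^j}E_{\tau_v(e)}\,e .
\]
The linear map $J\ket{\tau}=\sum_e\tau(e)\ket{\mu}\ox\ket{e}$ multiplies all
inner products by $\delta$, and
$\|\ket{F_v}-J\ket{\tau_v}\|\leq\eps\|\mu\|=\eps\sqrt{d\delta}$. Hence
\[
  \braket{F_u}{F_v}=\delta\,\braket{\tau_u}{\tau_v}+O(\eps\delta)
  \qquad\text{for all } u,v\in V(G)\cup\{0\}.
\]
Let $G^+$ be $G$ with an additional isolated vertex $*$, and let $F_*$ be the
complement of $F_0$ in a context, so that $\ket{F_*}=\ket{h}-\ket{F_0}$. For
$v\in V(G)$, eq.~(\ref{eq:vectors}) gives
\begin{equation}
  \label{eq:weights}
  w(F_v)=\delta\,q(v)+O(\eps\delta),\qquad w(F_*)=1-\delta+O(\eps\delta),
\end{equation}
and $\braket{F_*}{F_v}=\braket{F_v}{F_v}-\braket{F_0}{F_v}=O(\eps\delta)$. Thus
$\gamma_{uv}:=\braket{F_u}{F_v}=O(\eps\delta)$ for every orthogonal pair
$\{u,v\}$ of $G^+$.

\medskip
\underline{Exact orthogonality}:
By (\ref{eq:gram}), the $\gamma_{uv}$ are dyadic rationals. Let $\gamma$ be the
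sum of the $|\gamma_{uv}|$ over all orthogonal pairs, and
$\beta=1-8\gamma=1-O(\eps\delta)>0$. Since $\beta(1+8\gamma)\leq1$, some power
of $A$ has disjoint subsets $W$ and $W_{\{u,v\}}$ of weights $\beta$ and
$8\beta|\gamma_{uv}|$. Let $k$ be the length of the words of the $F_v$. For each
orthogonal pair, taken in an arbitrary order $(u,v)$, put
\[
  D_{uv}=a_0A^{k-1},\qquad
  D_{vu}=\begin{cases} b_0A^{k-1} & \text{if } \gamma_{uv}>0,\\
                       b_1A^{k-1} & \text{otherwise.}\end{cases}
\]
Then $\braket{D_{uv}}{D_{vu}}$ is $-\frac18$ in the first case and $\frac18$ in
the second. The testable events
\[
  X_v=F_vW+\sum_{u\perp v}D_{vu}W_{\{u,v\}},\qquad v\in V(G^+),
\]
satisfy $w(X_v)\geq\beta\,w(F_v)$, and for $u\perp v$,
\[
  \braket{X_u}{X_v}=\beta\gamma_{uv}+8\beta|\gamma_{uv}|\,\braket{D_{uv}}{D_{vu}}=0 .
\]

\medskip
\underline{Conclusion}:
By Theorem~\ref{thm:numeric}, $G^+$ is realizable with the weights $w(X_v)$. By
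(\ref{eq:weights}), the vertex $*$ has weight at least $1-\delta(1+O(\eps))$, and
each $v\in V(G)$ has weight at least $\delta(p(v)-O(\eps))$. As $*$ is orthogonal
to all other vertices, Lemma~\ref{lem:closure}(c) shows that $G$ is realizable
with weights at least $p(v)-O(\eps)$. Now let $\eps\to0$.
\end{proof}


\section{Consequences for graph parameters and the Shannon capacity}
\label{sec:parameters}
It was observed in \cite{ADRSW} that a submultiplicative upper bound on $\alpha$
which is at least as good as $\vartheta$ on \emph{all} graphs must equal
$\vartheta$. Our results need such a comparison on one graph only. Below,
$G\ast\overline{K}_m$ is the blow-up of $G$ with all multiplicities equal to $m$.

\begin{theo}
  \label{thm:axioms}
  Let $f$ be a real graph parameter such that
  $f(G\boxtimes G')\leq f(G)f(G')$ for all $G,G'$, and $f(H)\leq4$.
  \begin{enumerate}
  \item[(a)] If $f\geq\alpha$, then $f\geq\vartheta$.
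  \item[(b)] Suppose that $f(G)\leq f(G')$ whenever some map $V(G)\to V(G')$
     preserves orthogonality, and that $f$ is homogeneous: $f(K_1)=1$ and
     $f(G\ast\overline{K}_m)=m\,f(G)$. Then $f=\vartheta$.
  \end{enumerate}
  The Lov\'asz number has all of these properties.
\end{theo}
\begin{proof}
For (a), use $\alpha(G\boxtimes H^{\boxtimes k})\leq4^kf(G)$ and
Theorem~\ref{thm:main}. In (b) we have $f(\overline{K}_m)=m$, so $f\geq\alpha$ by
monotonicity, and $f\geq\vartheta$ by (a). On the other hand, the constant weight
$1/\vartheta(G)$ on $G$ is realizable by Theorem~\ref{thm:realizable}. For small
$\eps$, the preimages in $H^{\boxtimes k}$ of the events $F_v$ have at least
$m=\lceil4^k(1/\vartheta(G)-\eps)\rceil\geq1$ elements each. Choosing $m$ elements
from each gives an orthogonality preserving map from $G\ast\overline{K}_m$ to
$H^{\boxtimes k}$. Hence $m\,f(G)\leq4^k$, and $f(G)\leq\vartheta(G)$ as
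$\eps\to0$. For the last assertion see \ref{app:facts}.
\end{proof}

\begin{remark}
Part (a) applies to every point of the asymptotic spectrum of graphs
\cite{Zuiddam2019}. A spectral point that determines the Shannon capacity of $H$
cannot improve on $\vartheta$ for any graph at all.
\end{remark}

The Shannon capacity can be strictly superadditive under disjoint union
\cite{Alon1998}. If $\Theta(G')=\vartheta(G')$, then adding $G$ to $G'$ raises
the capacity by at most $\vartheta(G)$. Copies of $H$ achieve this in the limit,
for every $G$. We write $mH$ for the disjoint union of $m$ copies.

\begin{theo}
  \label{thm:union}
  For every graph $G$,
  \[
    \lim_{m\to\infty}\bigl(\Theta(G\sqcup mH)-\Theta(mH)\bigr)=\vartheta(G).
  \]
\end{theo}
\begin{proof}
As $\alpha$ and $\vartheta$ are additive, $\Theta(mH)=4m$ and
$\Theta(G\sqcup mH)\leq\vartheta(G)+4m$. Let
$t_k=\alpha(G\boxtimes H^{\boxtimes k})/4^k$. Consider any spectral point $f$,
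and write $f(H)=4(1+y)$ with $y\geq0$. Then
$f(G)\geq t_k(1+y)^{-k}\geq t_k(1-ky)$, and so
\[
  f(G\sqcup mH)=f(G)+4m(1+y)\geq t_k+4m+(4m-kt_k)\,y .
\]
By (\ref{eq:zuiddam}), $\Theta(G\sqcup mH)\geq t_k+4m$ as soon as $4m\geq kt_k$.
By Theorem~\ref{thm:main}, $t_k\to\vartheta(G)$.
\end{proof}


\section{Local orthogonality with the GHZ box as ancilla}
\label{sec:bell}
A Bell scenario consists of finitely many parties, each with finitely many
settings and outcomes. Its graph $G$ has a vertex $(\mathbf{o}|\mathbf{s})$ for
every list $\mathbf{s}$ of settings and every list $\mathbf{o}$ of outcomes. Two
vertices are orthogonal if some party has the same setting in both, but
different outcomes. A no-signalling \emph{box} $p(\mathbf{o}|\mathbf{s})$ is a
weight on this graph. Independent boxes $p$ and $p'$, held by separate groups of
parties, form the box $p\ox p'$, whose weighted graph is the strong product.

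A box satisfies \emph{local orthogonality (LO)} if $\alpha(G,p)\leq1$, and
LO$^\infty$ if all its tensor powers satisfy LO \cite{LO}. It is \emph{almost
quantum} \cite{NGHA2015} if and only if $\vartheta(G,p)=1$ \cite[Sec.~6]{AFLS}.
Every quantum box is almost quantum, and every almost quantum box obeys
Tsirelson's bound $2\sqrt2$ for the CHSH expression \cite{NGHA2015}.

The \emph{GHZ box} \cite{GHZ,Mermin1990} is the following quantum box of three
parties, each with settings $\mathsf{X},\mathsf{Y}$ and outcomes $\pm1$. The
product of the three outcomes is $+1$ if no party chooses $\mathsf{Y}$, and $-1$
if exactly two do. Subject to these constraints, the outcomes are uniformly
distributed.

\begin{theo}
  \label{thm:bell}
  For every no-signalling box $p$, in any Bell scenario, the following are
  equivalent.
  \begin{enumerate}
  \item[(a)] $p$ is almost quantum.
  \item[(b)] $p\ox\GHZ$ satisfies LO$^\infty$.
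  \item[(c)] $p\ox\GHZ^{\ox k}$ satisfies LO for every $k$.
  \end{enumerate}
  In particular, a single copy of any box that exceeds Tsirelson's bound violates
  LO when it is placed next to sufficiently many GHZ boxes.
\end{theo}
\begin{proof}
(a) implies (b) by (\ref{eq:mult}), since the GHZ box is almost quantum.
(b) implies (c), because an event of $p\ox\GHZ^{\ox k}$ can be multiplied by a
context of each of the $k-1$ further copies of $p$.

To show that (c) implies (a), we find $\Pi$ among the events of the GHZ box. For
$i=1,2,3$, take
\[
  \begin{array}{cll}
    \text{event} & \text{settings} & \text{outcomes}\\ \hline
    a_0 & \text{all } \mathsf{Y} & \text{all three equal}\\
    a_i & \text{all } \mathsf{Y} & \text{party } i \text{ differs from both others}\\
    b_0 & \text{all } \mathsf{X} & \text{all } {+1}\\
    b_i & \text{all } \mathsf{X} & {+1} \text{ for party } i,\ {-1} \text{ for the others}\\
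    c_i & \mathsf{X} \text{ for party } i,\ \mathsf{Y} \text{ for the others}
        & {-1} \text{ for party } i,\ \text{the others equal.}
  \end{array}
\]
The probabilities are $\frac14$ for the $a$'s and $b$'s, and $\frac12$ for the
$c$'s. The $a$'s are pairwise orthogonal, and so are the $b$'s. Party $i$ makes
$c_i$ orthogonal to $b_0$ and $b_i$. For $\{i,j,l\}=\{1,2,3\}$, the parties $j$
and $l$ have equal $\mathsf{Y}$-outcomes in $c_i$ and unequal ones in $a_j$ and
$a_l$, so $c_i\perp a_j,a_l$.

Substituting these events for the letters turns every event of
$(G,p)\boxtimes\Pi^k$ into an event of $p\ox\GHZ^{\ox k}$ of the same weight. So
(c) gives $\alpha((G,p)\boxtimes\Pi^k)\leq1$ for all $k$, and
$\vartheta(G,p)\leq1$ by Theorem~\ref{thm:main}. The opposite inequality holds
because $p$ has a context.
\end{proof}

\begin{remark}
The table shows where $\Pi$ comes from: it is a fragment of Mermin's parity
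argument \cite{Mermin1990}, and the events $a_i$, $c_i$ and $b_0$ have the
pattern of the quantum pigeonhole effect \cite{Pigeonhole}. Note also that the
events in Theorem~\ref{thm:realizable} are not required to be produced by local
operations, and that their weights are approximate. There is thus no conflict
with the non-existence of universal boxes for exact local simulation
\cite{Dupuis2007}.
\end{remark}


\section{Discussion}
\label{sec:discussion}
The duality (\ref{eq:adrsw}) expresses the Lov\'asz number of one graph through
the Lov\'asz numbers of all others. We have seen that the supremum can be
restricted to the powers of one graph on $14$ vertices, for which the denominator
is simply $4^k$. Behind this is the fact that the independent sets of these
powers reproduce, up to arbitrarily small errors in the weights, every weighted
graph allowed by the Lov\'asz bound. In physical terms, local orthogonality and
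the existence of one ideal three-qubit experiment enforce all almost quantum
constraints, for any number of parties, settings and outcomes.

\medskip
Several questions remain. We have made no attempt to bound the exponent $k$
needed for a given accuracy in Theorem~\ref{thm:main}, and we do not know the
true rate of convergence. Nor do we know which graphs can replace $H$.
Section~\ref{sec:hardy} needs only a Hardy configuration, whereas
Sections~\ref{sec:vectors} and \ref{sec:approx} use more of the structure of
$\Pi$. Is Hardy's paradox alone already sufficient?

Our proof also depends on the perfect correlations of the GHZ box. It does not
decide whether LO$^\infty$, with no ancilla, implies Tsirelson's bound
\cite{LO}, and for the same reason it says nothing about the Shannon capacity
of a graph such as $C_7$ on its own. It does suggest a way to approach the former
problem. Suppose that the powers of the quantum box attaining Tsirelson's bound
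could realize $\Pi$. Every box exceeding that bound can be turned into the quantum one by
local operations and shared randomness, so it would supply its own ancillas,
and would violate LO$^\infty$ by Theorem~\ref{thm:main}.


\appendix

\section{Known properties of the Lov\'asz number and the Shannon capacity}
\label{app:facts}
For a weighted graph, $\alpha(G,p)$ is the largest weight of an independent set.
The weighted Lov\'asz number has the two equivalent descriptions
\cite{GLS1986,Knuth1994}
\begin{align}
  \label{eq:min}
  \vartheta(G,p) &= \min\, t \ \text{ s.t. }\ t\geq0,\ \
       p(v)\leq t\,\braket{\psi}{\phi_v}^2\ \ \forall v,\ \
       \{\ket{\phi_v}\}\text{ is an OR of } G,\ \ \|\psi\|=1\\
  \label{eq:max}
     &= \max \sum_v p(v)\,\braket{\psi}{\phi_v}^2 \ \text{ s.t. }\
       \{\ket{\phi_v}\}\text{ is an OR of } \overline{G},\ \ \|\psi\|=1 .
\end{align}
It is continuous, monotone and positively homogeneous in $p$, it equals
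$\vartheta(G)$ for $p=1$, and
\begin{equation}
  \label{eq:mult}
  \alpha(G,p)\leq\vartheta(G,p),\qquad
  \vartheta\bigl((G,p)\boxtimes(G',p')\bigr)=\vartheta(G,p)\,\vartheta(G',p').
\end{equation}
The \emph{blow-up} of $G$ with positive integer multiplicities $p(v)$ replaces
each vertex $v$ by $p(v)$ non-adjacent copies, and joins all copies of adjacent
vertices. Its independence number and Lov\'asz number are $\alpha(G,p)$ and
$\vartheta(G,p)$. The Lov\'asz number is additive under disjoint union, and by
(\ref{eq:min}) it is monotone under orthogonality preserving maps. For these
facts see \cite{Knuth1994} and \cite[App.~A]{AFLS}.

\medskip
A \emph{spectral point} is a non-negative graph parameter $f$ with $f(K_1)=1$
that is additive under disjoint union, multiplicative under the strong product,
and monotone under orthogonality preserving maps. Every spectral point satisfies
$f\geq\alpha$. Zuiddam \cite{Zuiddam2019} proved that for every graph $G$,
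\begin{equation}
  \label{eq:zuiddam}
  \Theta(G)=\min\bigl\{f(G) : f \text{ a spectral point}\bigr\}.
\end{equation}


\begin{thebibliography}{99}

\bibitem{Shannon1956}
C.~E. Shannon, The zero error capacity of a noisy channel,
IRE Trans. Inform. Theory 2 (3) (1956) 8--19.

\bibitem{Lovasz1979}
L.~Lov\'asz, On the Shannon capacity of a graph,
IEEE Trans. Inform. Theory 25 (1979) 1--7.

\bibitem{Haemers1979}
W.~Haemers, On some problems of Lov\'asz concerning the Shannon capacity of a graph,
IEEE Trans. Inform. Theory 25 (1979) 231--232.

\bibitem{DuanWinter2016}
R.~Duan, A.~Winter, No-signalling-assisted zero-error capacity of quantum channels
and an information theoretic interpretation of the Lov\'asz number,
IEEE Trans. Inform. Theory 62 (2016) 891--914.

\bibitem{Rosenfeld1967}
M.~Rosenfeld, On a problem of C.~E. Shannon in graph theory,
Proc. Amer. Math. Soc. 18 (1967) 315--319.

\bibitem{Hales1973}
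R.~S. Hales, Numerical invariants and the strong product of graphs,
J. Combin. Theory Ser. B 15 (1973) 146--155.

\bibitem{ADRSW}
A.~Ac\'{\i}n, R.~Duan, D.~E. Roberson, A.~B. Sainz, A.~Winter,
A new property of the Lov\'asz number and duality relations between graph parameters,
Discrete Appl. Math. 216 (2017) 489--501; arXiv:1505.01265.

\bibitem{Cabello2013}
A.~Cabello, Simple explanation of the quantum violation of a fundamental inequality,
Phys. Rev. Lett. 110 (2013) 060402.

\bibitem{LO}
T.~Fritz, A.~B. Sainz, R.~Augusiak, J.~B. Brask, R.~Chaves, A.~Leverrier, A.~Ac\'{\i}n,
Local orthogonality as a multipartite principle for quantum correlations,
Nat. Commun. 4 (2013) 2263.

\bibitem{Yan2013}
B.~Yan, Quantum correlations are tightly bound by the exclusivity principle,
Phys. Rev. Lett. 110 (2013) 260406; arXiv:1303.4357.

\bibitem{ATC2014}
B.~Amaral, M.~Terra Cunha, A.~Cabello,
Exclusivity principle forbids sets of correlations larger than the quantum set,
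Phys. Rev. A 89 (2014) 030101; arXiv:1306.6289.

\bibitem{AFLS}
A.~Ac\'{\i}n, T.~Fritz, A.~Leverrier, A.~B. Sainz,
A combinatorial approach to nonlocality and contextuality,
Comm. Math. Phys. 334 (2015) 533--628; arXiv:1212.4084.

\bibitem{NVT2024}
J.~Nogueira, C.~Vieira, M.~Terra Cunha,
Unexpected consequences of post-quantum theories in the graph-theoretical approach
to correlations, arXiv:2411.09036 (2024).

\bibitem{Cabello2019}
A.~Cabello, Quantum correlations from simple assumptions,
Phys. Rev. A 100 (2019) 032120; arXiv:1801.06347.

\bibitem{Cabello2026}
A.~Cabello, Plenitude of ideal correlations explains quantum theory,
arXiv:2611.21448 (2026).

\bibitem{Schrijver1979}
A.~Schrijver, A comparison of the Delsarte and Lov\'asz bounds,
IEEE Trans. Inform. Theory 25 (1979) 425--429.

\bibitem{Hardy1993}
L.~Hardy, Nonlocality for two particles without inequalities for almost all
entangled states, Phys. Rev. Lett. 71 (1993) 1665--1668.

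\bibitem{CBTB2013}
A.~Cabello, P.~Badziag, M.~Terra Cunha, M.~Bourennane,
Simple Hardy-like proof of quantum contextuality,
Phys. Rev. Lett. 111 (2013) 180404.

\bibitem{AV1991}
Y.~Aharonov, L.~Vaidman, Complete description of a quantum system at a given time,
J. Phys. A 24 (1991) 2315--2328.

\bibitem{Naik2023}
S.~G. Naik, G.~L. Sidhardh, S.~Sen, A.~Roy, A.~Rai, M.~Banik,
Distilling nonlocality in quantum correlations,
Phys. Rev. Lett. 130 (2023) 220201.

\bibitem{Wilce2009}
A.~Wilce, Test spaces, in: Handbook of Quantum Logic and Quantum Structures:
Quantum Logic, Elsevier, 2009, pp.~443--549.

\bibitem{Zuiddam2019}
J.~Zuiddam, The asymptotic spectrum of graphs and the Shannon capacity,
Combinatorica 39 (2019) 1173--1184; arXiv:1807.00169.

\bibitem{Alon1998}
N.~Alon, The Shannon capacity of a union, Combinatorica 18 (1998) 301--310.

\bibitem{NGHA2015}
M.~Navascu\'es, Y.~Guryanova, M.~J. Hoban, A.~Ac\'{\i}n,
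Almost quantum correlations, Nat. Commun. 6 (2015) 6288; arXiv:1403.4621.

\bibitem{GHZ}
D.~M. Greenberger, M.~A. Horne, A.~Zeilinger, Going beyond Bell's theorem, in:
Bell's Theorem, Quantum Theory and Conceptions of the Universe, Kluwer, 1989,
pp.~69--72.

\bibitem{Mermin1990}
N.~D. Mermin, Quantum mysteries revisited, Amer. J. Phys. 58 (1990) 731--734.

\bibitem{Pigeonhole}
Y.~Aharonov, F.~Colombo, S.~Popescu, I.~Sabadini, D.~C. Struppa, J.~Tollaksen,
Quantum violation of the pigeonhole principle and the nature of quantum correlations,
Proc. Natl. Acad. Sci. USA 113 (2016) 532--535.

\bibitem{Dupuis2007}
F.~Dupuis, N.~Gisin, A.~Hassidim, A.~A. M\'ethot, H.~Pilpel,
No nonlocal box is universal, J. Math. Phys. 48 (2007) 082107;
arXiv:quant-ph/0701142.

\bibitem{GLS1986}
M.~Gr\"otschel, L.~Lov\'asz, A.~Schrijver, Relaxations of vertex packing,
J. Combin. Theory Ser. B 40 (1986) 330--343.

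\bibitem{Knuth1994}
D.~E. Knuth, The sandwich theorem, Electron. J. Combin. 1 (1994) A1.

\end{thebibliography}

\end{document}
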